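\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\xx}{\mathbf{x}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
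\numberwithin{equation}{section}

\title[Effective expansion in infinite volume]{Effective expansion in infinite volume: the entropy formula for coupled map lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Pesin's entropy formula for infinite lattices of smooth maps or flows, with no hyperbolicity assumption and at any coupling strength. For every space-time invariant measure of finite specific entropy, the entropy per site and per unit time equals the sum of the positive Lyapunov exponents per site. This follows from a lower bound for entropy by an ``effective'' rate of expansion. We also prove that every $C^\infty$ lattice map of finite range has a measure of maximal entropy. Our examples include Gibbs states of the classical Heisenberg model.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Lattice maps and space-time entropy}

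Let $M\subset\RR^D$ be a closed smooth $k$-dimensional manifold with the induced metric. Give $X=M^{\ZZ^d}$ the product topology, and let $(\sigma^ix)_j=x_{i+j}$ be the shifts. A \emph{lattice map} is a continuous map $F\colon X\to X$ that commutes with the shifts, so that $F(x)_i=f(\sigma^ix)$ for some $f\colon X\to M$. We do not require $F$ to be invertible. Write $\MMM$ for the set of Borel probability measures invariant under both $F$ and the shifts.

Given a finite Borel partition $\QQQ$ of $M$ and a finite set $B\subset\ZZ_{\ge0}\times\ZZ^d$, let $\QQQ^B$ be the partition of $X$ that records the atom of $\QQQ$ containing $(F^tx)_i$ for each $(t,i)\in B$. Put $\Lambda_L=[0,L)^d\cap\ZZ^d$. The \emph{space-time entropy} of $\mu\in\MMM$ is
\[
h(\mu)=\sup_\QQQ h(\mu,\QQQ),\qquad
h(\mu,\QQQ)=\lim_{n,L\to\infty}\frac1{nL^d}H_\mu\big(\QQQ^{[0,n)\times\Lambda_L}\big).
\]
The limit is also the infimum over $n$ and $L$. This is the Kolmogorov--Sinai entropy of the action generated by $F$ and the shifts, and it has the usual properties: it is affine in $\mu$, does not increase under factors, is multiplied by $n$ when $F$ is replaced by $F^n$, and is the limit of $h(\mu,\QQQ)$ as $\diam\QQQ\to0$.

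In finite dimensions, entropy is at most the sum of the positive Lyapunov exponents \cite{Ru78}, and Pesin \cite{Pe77} proved that equality holds for smooth invariant measures. For spatially extended systems both quantities are expected to be proportional to the volume; see Ruelle \cite{Ru82}, Livi, Politi, and Ruffo \cite{LPR86}, and Sinai \cite{Si96}. This leads to the problem of whether Pesin's formula holds per site in the infinite system. It is known to hold for weakly coupled uniformly hyperbolic maps \cite{Do97,Ji99} and for algebraic systems \cite{LSW90}. To our knowledge the general case has remained open.

We solve this problem under the following smoothness condition, which is assumed from now on.
\begin{enumerate}[label=\textup{\textbf{(H)}}]
\item\label{H} The partial derivatives $\partial_jf(x)\colon T_{x_j}M\to T_{f(x)}M$ exist and are continuous in $x$; we extend them by zero on the normal spaces. There are $\alpha\in(0,1]$ and summable weights $w_j\ge0$ such that $\|\partial_jf(x)\|\le w_j$ and
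\[
\Big|f(y)-f(x)-\sum_j\partial_jf(x)(y_j-x_j)\Big|\le\sum_jw_j|y_j-x_j|^{1+\alpha}
\]
for all $x,y\in X$.
\end{enumerate}
We put $W=\max(1,\sum_jw_j)$. No smallness of the weights is required. Condition \ref{H} holds if $f$ is $C^{1+\alpha}$ and has \emph{finite range}, meaning that it depends on finitely many coordinates. It also holds for time-one maps of smooth vector fields of finite range (Theorem \ref{thm:flow}).

Absolute continuity with respect to a product measure is too restrictive on an infinite lattice. We use its standard substitute from statistical mechanics.

\begin{definition}
A shift-invariant probability measure $m$ has \emph{finite specific entropy} if its marginal on each $M^{\Lambda_L}$ has a density $p_L$ with respect to volume and $s(m):=\sup_LL^{-d}\int p_L\log p_L<\infty$.
\end{definition}

Every shift-invariant Gibbs measure of an absolutely summable interaction, with volume as the a priori measure, has this property because $p_L\le e^{CL^d}$. This is so at all temperatures.

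\subsection{Effective expansion}\label{sec:effective}

The $L$-periodic configurations form an $F$-invariant set $X_L$, which we identify with the manifold $M^{\Lambda_L}$. Let $F_L=F|_{X_L}$, and let $\pi_Lx\in X_L$ be the configuration that agrees with $x$ on $\Lambda_L$. We say that probability measures $m_L$ on $X_L$ \emph{approximate} $m$ if $L^{-d}\sum_{i\in\Lambda_L}\sigma^i_*m_L\to m$ in the weak* topology; here $L$ may run through a subsequence. For example, $(\pi_L)_*m$ approximates $m$ whenever $m$ is shift-invariant.

For a linear map $A$ with singular values $s_j(A)$, write
\[
\phi(A)=\sum_j\log^+s_j(A)=\log\max_{l\ge0}\|\wedge^lA\|.
\]
Following Sinai \cite{Si96}, we define the Lyapunov spectrum of the infinite system by letting first the volume and then the time tend to infinity.

\begin{proposition}\label{prop:spectrum}
If $m_L$ approximates $m$, then for each $n$ the weak* limit
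\[
\LLL^m_n=\lim_{L\to\infty}\frac1{L^d}\int\sum_j\delta_{\frac1n\log s_j(DF_L^n(x))}\,dm_L(x)
\]
exists on $[-\infty,\log W]$ and depends only on $m$. The functions
\[
\phi_n(m)=\lim_{L\to\infty}\frac1{L^d}\int\phi(DF^n_L)\,dm_L
\]
are continuous and affine in $m$, and $\phi_{n+n'}(m)\le\phi_n(m)+\phi_{n'}(F^n_*m)$. If $\mu\in\MMM$, then $\LLL_n^\mu$ converges as $n\to\infty$ to a measure $\LLL^\mu$ of mass $k$.
\end{proposition}

The sum of the positive exponents per site is therefore
\[
\lambda^+(\mu):=\int\max(\lambda,0)\,d\LLL^\mu(\lambda)=\lim_{n\to\infty}\frac{\phi_n(\mu)}n=\inf_n\frac{\phi_n(\mu)}n.
\]

Now let $m$ be a shift-invariant probability measure that need not be $F$-invariant. By compactness there is a sequence $n_j\to\infty$ along which the limits
\begin{equation}\label{eqn:limits}
\mu=\lim_{j\to\infty}\frac1{n_j}\sum_{t<n_j}F^t_*m\in\MMM,\qquad
\lambda^u=\lim_{j\to\infty}\frac{\phi_{n_j}(m)}{n_j}
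\end{equation}
exist. Define the \emph{defect} by
\begin{equation}\label{eqn:defect}
\Delta=\tfrac1\alpha\big(\lambda^+(\mu)-\lambda^u\big).
\end{equation}
It is non-negative by Lemma \ref{lem:average} below. It measures the expansion that is present in time windows of bounded length but is cancelled when these windows are composed. We call $\lambda^u-\Delta$ the \emph{effective expansion rate}.

\subsection{Main results}

\begin{thma}\label{thm:A}
Let $F$ be a lattice map satisfying \ref{H}. Then $h(\mu)\le\lambda^+(\mu)$ for every $\mu\in\MMM$. If $\mu\in\MMM$ has finite specific entropy, then
\begin{equation}\label{eqn:pesin}
h(\mu)=\int\max(\lambda,0)\,d\LLL^\mu(\lambda).
\end{equation}
\end{thma}

The lower bound in \eqref{eqn:pesin} is the stationary case of the next result, which also applies to dissipative systems.

\begin{thma}\label{thm:B}
Let $F$ be a lattice map satisfying \ref{H}, let $m$ be a shift-invariant probability measure of finite specific entropy, and let $\mu,\lambda^u,\Delta$ be as in \eqref{eqn:limits}--\eqref{eqn:defect}. Then
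\[
h(\mu)\ge\lambda^u-\Delta.
\]
In particular, if $\Delta=0$ then $\mu$ satisfies \eqref{eqn:pesin}.
\end{thma}

In finite dimensions the entropy formula characterizes measures that are absolutely continuous along unstable manifolds \cite{LY85}. Thus the last assertion is a lattice counterpart of a criterion for the existence of SRB measures.

Similar control of the defect, scale by scale, extends Newhouse's theorem \cite{Ne89} to infinite volume.

\begin{thma}\label{thm:C}
If $f$ is $C^\infty$ and has finite range, then $h$ is upper semi-continuous on $\MMM$. Consequently $h(\mu)+\int\psi\,d\mu$ attains its maximum on $\MMM$ for every continuous $\psi\colon X\to\RR$. In particular, there is a measure of maximal space-time entropy.
\end{thma}

\subsection{Related results}

The rigorous ergodic theory of coupled map lattices began with Bunimovich and Sinai \cite{BS88} and Pesin and Sinai \cite{PS91}; see also \cite{BK96,JP98}. These papers treat small couplings of uniformly expanding or hyperbolic maps by the methods of high-temperature statistical mechanics. In that regime the relation between space-time entropy and expansion was established by Dolgopyat \cite{Do97} and Jiang \cite{Ji99}, whose results are the closest predecessors of Theorem \ref{thm:A}. They concern SRB measures, which may be singular, so they are not all contained in Theorem \ref{thm:A}. What is new here is that neither hyperbolicity nor weak coupling is needed.

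When $M$ is a circle and $F=P(\sigma)$ for a non-zero integer Laurent polynomial $P$, formula \eqref{eqn:pesin} says that Haar measure has entropy $\int_{\mathbb T^d}\log^+|P|$. This is a case of the theorem of Lind, Schmidt, and Ward \cite{LSW90}. The space-time entropy of the hard sphere gas was studied by Sinai and Chernov \cite{SC82}. Proposition \ref{prop:spectrum} is elementary, and much more precise multiplicative ergodic theorems of this kind are available \cite{BHL21}. The upper bound in Theorem \ref{thm:A} is Ruelle's argument with the dependence on dimension made explicit.

The idea behind Theorem \ref{thm:B} comes from the work of Climenhaga, Dolgopyat, and Pesin \cite{CDP16} on effective hyperbolicity, which builds on \cite{CP16}. They push forward volume, treat each orbit as a non-stationary sequence of maps, and allow domination to fail at the price of subtracting $\frac1\alpha\max(0,\lambda^s-\lambda^u)$ from the expansion rate. To compare this with \eqref{eqn:defect}, take $A=\operatorname{diag}(e^{\lambda^u},e^{\lambda^s})$ with $\lambda^u\lambda^s\le0$. Then $\phi(A)-\lambda^u=\max(0,\lambda^s-\lambda^u)$. Thus \eqref{eqn:defect} is a version of their defect that needs no cones and can be counted per site. Their geometric tools are not available on an infinite lattice, and \S\ref{sec:overview} explains what replaces them.

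A loss of Lyapunov exponent divided by the H\"older exponent also governs small-scale entropy in the theory of symbolic extensions \cite{DM09,Bu12}. For recent results in any finite dimension on semi-continuity of entropy, symbolic extensions, and SRB measures, see \cite{LTTY26,LY26,BOB25}. For lattices one needs errors that grow only linearly with the dimension, and estimates that use no gap in the Lyapunov spectrum.

Our results have two limitations. The single-site space must be compact. Also, we do not prove that the limits in time and volume can be exchanged, although Theorem \ref{thm:finite} gives one of the two inequalities.

Applications are stated in \S\ref{sec:app}. After the overview in \S\ref{sec:overview}, we prove Theorems \ref{thm:A} and \ref{thm:B} in \S\ref{sec:main}, using lemmas established in \S\ref{sec:technical}. Theorem \ref{thm:C} is proved in \S\ref{sec:usc}, and the applications in \S\ref{sec:app-pf}.

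\section{Applications}\label{sec:app}

\subsection{Large finite systems and Gibbs states}

Simulations measure the exponents of large periodic systems. Our first application shows that if the sum of the positive ones grows like the volume, then the infinite system has positive space-time entropy.

\begin{theorem}\label{thm:finite}
Let $\nu_L$ be $F_L$-invariant measures that approximate a measure $\mu$ of finite specific entropy. Let $\Sigma^+(\nu_L)$ be the integrated sum of the positive Lyapunov exponents of $(F_L,\nu_L)$. Then
\[
\limsup_{L\to\infty}\frac{h(F_L,\nu_L)}{L^d}\le\limsup_{L\to\infty}\frac{\Sigma^+(\nu_L)}{L^d}\le h(\mu).
\]
\end{theorem}

The classical Heisenberg model has $M=S^2$ and equations of motion
\[
\dot x_i=x_i\times\sum_{|j-i|=1}x_j.
\]
Its energy on $X_L$ is $\mathcal H_L=-\sum x_i\cdot x_j$, summed over the edges of the discrete torus. By a \emph{periodic Gibbs state} we mean a weak* limit point, as $L\to\infty$, of the probability measures proportional to $e^{-b\mathcal H_L}\,d\vol$, where $b\in\RR$.

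\begin{theorem}\label{thm:flow}
Let $\xi$ be a smooth function of finitely many coordinates with $\xi(x)\in T_{x_0}M$. Then the time-one map of $\dot x_i=\xi(\sigma^ix)$ satisfies \ref{H}. For the Heisenberg model, \eqref{eqn:pesin} holds for every periodic Gibbs state, in every dimension and at every temperature.
\end{theorem}

\subsection{A strongly coupled lattice with a neutral fixed point}

Let $M=\RR^2/\ZZ^2$, embedded isometrically in $\RR^4$. Fix an integer $K\ge1$, put $g(s)=K(s-\frac1{2\pi}\sin2\pi s)$, and define $F(q,p)=(q',p')$ by
\begin{equation}\label{eqn:example}
p_i'=p_i+\sum_{|j-i|=1}g(q_i-q_j),\qquad q_i'=q_i+p_i'.
\end{equation}
The uncoupled map is integrable, so any instability is caused by the coupling. The derivative at the fixed point $0$ is unipotent, so no $F_L$ has a dominated splitting.

\begin{theorem}\label{thm:example}
The map \eqref{eqn:example} preserves the product Lebesgue measure $\mu$, and $h(\mu)\ge\frac14\log(1+8dK)$.
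\end{theorem}

\section{Overview of proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:overview}

\subsection{What is lost in infinite volume}

The proofs of the entropy formula in \cite{Pe77,Ma81} separate the expanding directions from the others, and use returns to a set where this splitting is uniform. In \cite{CDP16} the corresponding role is played by effective hyperbolic times. On an infinite lattice there are two obstacles. The support of $\LLL^\mu$ may fill an interval around $0$, so there need be no splitting with a gap. Moreover, any local event of positive probability typically occurs somewhere at every time, so no time is good for all sites at once.

We therefore do not wait for good times. At each spatial scale we bound the number of directions in which the linearized dynamics fails to control true orbits, and then we add up these numbers over all scales.

\subsection{Observing an orbit through noise}\label{sec:noise}

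Fix $L$ and $n$, and put $V=L^d$. Given $x\in X_L$, write
\[
\xx=\Phi(x)=(x,F_Lx,\dots,F_L^nx)\in\RR^{DV(n+1)},\qquad A_t=DF_L(F_L^tx).
\]
The \emph{orbit operator} acts on sequences of tangent vectors $v_t\in T_{F_L^tx}X_L$ by
\[
J(v_0,\dots,v_n)=(v_{t+1}-A_tv_t)_{0\le t<n}.
\]
It is a finite section of the operator used by Mather \cite{Ma68} to characterize uniform hyperbolicity. It is onto and its kernel has dimension $kV$. Hence $\Gamma=\Gamma(x)=JJ^*$ is positive definite.

Let $x$ be random, let $Z$ be an independent standard Gaussian vector in $\RR^{DV(n+1)}$, and put $Y=\xx+\rho Z$. Define
\[
\III(\rho)=I(\xx;Y),\qquad e(\rho)=\rho^{-2}\,\EE\big|\xx-\EE(\xx\mid Y)\big|^2,
\]
where $I$ denotes mutual information. The quantity $\III(\rho)$ is the entropy of the orbit seen at scale $\rho$, and $e(\rho)$ is a measure of dimension at that scale \cite{WV11}. They are related by the identity of Guo, Shamai, and Verd\'u \cite[Theorem 2]{GSV05}, which holds for any random vector with a finite second moment:
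\begin{equation}\label{eqn:gsv}
\III(\rho')-\III(\rho)=\int_{\rho'}^\rho e(u)\,\frac{du}u\qquad(0<\rho'<\rho).
\end{equation}

As $\rho'\to0$ with $n$ and $L$ fixed, $\III(\rho')$ detects the full Jacobian of $\Phi$, which is at least $e^{\phi(DF_L^n)}$. We must show that most of this information is already visible at a scale $\rho$ independent of $n$ and $L$.

If two orbits differ by $\rho v$, then $Jv$ has size about $\rho^\alpha$ per site. So, apart from the kernel, $e(\rho)$ should be at most the number of singular values of $J$ below $\rho^\alpha$. In the integral \eqref{eqn:gsv}, a singular value $s$ then costs at most $\frac1\alpha\log\frac1s$. This is the source of the factor $\frac1\alpha$. The sum of these costs is bounded by the defect through a determinant identity of Thouless type \cite{Th72}; compare \cite{Kn99,SS15}, where such identities are applied to the standard map.

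\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:main}

The lemmas stated in this section are proved in \S\ref{sec:technical}. All norms are Euclidean, and $DF_L$ is extended by zero on normal vectors when necessary.

\subsection{Preliminary reductions}

\begin{lemma}\label{lem:basic}
Every iterate of $F$ satisfies \ref{H} with the same $\alpha$. Each $F_L$ is $C^1$, with $\|DF_L\|\le W$ and
\begin{equation}\label{eqn:taylor}
|F_Ly-F_Lx-DF_L(x)(y-x)|^2\le W^2\sum_{i\in\Lambda_L}|y_i-x_i|^{2+2\alpha}.
\end{equation}
For each fixed $t$ we have
\begin{equation}\label{eqn:periodize}
\lim_{L\to\infty}\ \sup_{x\in X}L^{-d}\,|F_L^t(\pi_Lx)-\pi_L(F^tx)|^2=0.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:average}
Let $a_n$ be concave functions on the shift-invariant probability measures such that $0\le a_n\le cn$ and $a_{n+n'}(\nu)\le a_n(\nu)+a_{n'}(F^n_*\nu)$. Then for $n\ge l$ we have
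\[
\frac{a_n(\nu)}n\le\frac1l\,a_l\Big(\frac1n\sum_{t<n}F^t_*\nu\Big)+\frac{2cl}n.
\]
\end{lemma}

Lemma \ref{lem:average} applies to $\phi_n$ with $c=k\log W$, and gives $\lambda^u\le\lambda^+(\mu)$ in \eqref{eqn:limits}.

\subsection{The upper bound}\label{sec:ruelle}

We show that every $\mu\in\MMM$ satisfies
\begin{equation}\label{eqn:ruelle}
h(\mu)\le\phi_1(\mu)+3D.
\end{equation}
Applying this to $F^n$, dividing by $n$, and letting $n\to\infty$ gives $h(\mu)\le\lambda^+(\mu)$.

Let $\QQQ$ be the partition of $M$ by a grid of side $\eps$ in $\RR^D$, where $W(\sqrt D\eps)^\alpha\le1$. Put $N=DL^d$, $R=\eps\sqrt N$, and $\mathcal P=\QQQ^{\{0\}\times\Lambda_L}$. Let $B_R$ be the ball of radius $R$ about $0$ in $\RR^N$. Fix $x\in X$ and let $A=DF_L(\pi_Lx)$.

If $y\in\mathcal P(x)$, then $|\pi_Ly-\pi_Lx|\le R$, and the Taylor remainder in \eqref{eqn:taylor} has norm at most $R$. For large $L$, \eqref{eqn:periodize} gives $|\pi_L(Fy)-F_L(\pi_Ly)|\le R$. The grid cube in $\RR^N$ containing $\pi_L(Fy)$ has diameter $R$, so it lies in
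\[
F_L(\pi_Lx)+A(B_R)+B_{3R}.
\]
This set is contained in an ellipsoid with semi-axes $4R\max(1,s_j(A))$. The unit ball of $\RR^N$ has volume at most $(2\pi e/N)^{N/2}$. Comparing volumes, we see that $\mathcal P(x)$ meets at most $(32\pi e)^{N/2}e^{\phi(A)}\le e^{3N+\phi(A)}$ atoms of $F^{-1}\mathcal P$. Therefore
\[
h(\mu,\QQQ)\le L^{-d}H_\mu(F^{-1}\mathcal P\mid\mathcal P)\le3D+L^{-d}\int\phi(DF_L(\pi_Lx))\,d\mu(x).
\]
Letting $L\to\infty$ and then $\eps\to0$ proves \eqref{eqn:ruelle}.

\subsection{An inequality in finite volume}

We use the notation of \S\ref{sec:noise}. In this subsection $x\in X_L$ is a random point with a density $p$ such that $\int p\log p<\infty$. No invariance is assumed.

\begin{lemma}\label{lem:det}
For every $x\in X_L$ and $0<\tau\le1$ we have
\begin{gather}
\tfrac12\log\det\Gamma=\log\Jac\Phi(x)\ge\phi(DF_L^n(x)),\label{eqn:det1}\\
\tfrac12\log\det(\Gamma+\tau^2)\le\sum_{t<n}\phi(A_t)+knV.\label{eqn:det2}
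\end{gather}
\end{lemma}

The next lemma is the main estimate. It takes the place of a Hadamard--Perron theorem.

\begin{lemma}\label{lem:key}
There is $C=C(M,W,\alpha)$ such that for all $L,n\ge1$ and $\rho,\tau>0$,
\[
e(\rho)\le kV+\EE\tr\frac{\tau^2}{\tau^2+\Gamma}+CnV\Big(\tau^2+\frac{\rho^{2\alpha}}{\tau^2}\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:fine}
For fixed $L$ and $n$,
\[
\liminf_{\rho\to0}\big(\III(\rho)+kV\log\rho\big)\ge\EE\log\Jac\Phi-\int p\log p-3kV.
\]
\end{lemma}

Together these give a finite-volume form of Theorem \ref{thm:B}.

\begin{proposition}\label{prop:finite}
Let $0<\beta<\alpha$ and $\gamma=2\min(\beta,\alpha-\beta)$. There is $C=C(M,W,\alpha,\beta)$ such that for all $L,n\ge1$ and $0<\rho\le1$,
\begin{multline*}
\III(\rho)\ge\Big(1+\frac1\beta\Big)\EE\phi(DF_L^n)-\frac1\beta\Big(\sum_{t<n}\EE\phi(A_t)+knV\Big)\\
-\int p\log p-3kV-CnV\rho^\gamma.
\end{multline*}
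\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:key} at scale $u$ with $\tau=u^\beta$. Since
\[
\int_0^\rho\tr\frac{u^{2\beta}}{u^{2\beta}+\Gamma}\,\frac{du}u=\frac1{2\beta}\log\frac{\det(\Gamma+\rho^{2\beta})}{\det\Gamma},
\]
the identity \eqref{eqn:gsv} gives, for $\rho'<\rho$,
\[
\III(\rho')-\III(\rho)\le kV\log\frac\rho{\rho'}+\frac1{2\beta}\EE\log\frac{\det(\Gamma+\rho^{2\beta})}{\det\Gamma}+CnV\rho^\gamma.
\]
Discard the term $kV\log\rho\le0$, let $\rho'\to0$ using Lemma \ref{lem:fine}, and apply Lemma \ref{lem:det}.
\end{proof}

\subsection{Passing to infinite volume}

Let $m,\mu,\lambda^u$ be as in Theorem \ref{thm:B}. We claim that
\begin{equation}\label{eqn:one-step}
h(\mu)\ge\Big(1+\frac1\alpha\Big)\lambda^u-\frac1\alpha\big(\phi_1(\mu)+k\big).
\end{equation}

Choose a partition $\QQQ$ of $M$ with $\diam\QQQ\le\eps$ whose boundary is null for the one-site marginal of $\mu$. For shift-invariant $\nu$ put
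\[
G_n(\nu)=\lim_{L\to\infty}L^{-d}H_\nu(\QQQ^{[0,n)\times\Lambda_L})=\inf_LL^{-d}H_\nu(\QQQ^{[0,n)\times\Lambda_L}).
\]
These functions satisfy the hypotheses of Lemma \ref{lem:average} with $c=\log\#\QQQ$. Each $G_l$ is upper semi-continuous at $\mu$, because the partitions $\QQQ^B$ have $\mu$-null boundaries. Hence
\begin{equation}\label{eqn:Gn}
\limsup_{j\to\infty}\frac{G_{n_j+1}(m)}{n_j}\le\inf_l\frac{G_l(\mu)}l\le h(\mu).
\end{equation}

Let $y\in X$ have law $m$, let $Z$ be independent of $y$, and take $x=\pi_Ly$. Let $\zeta$ be the atom of $\QQQ^{[0,n]\times\Lambda_L}$ containing $y$. Choosing a point in each atom of $\QQQ$ associates to $\zeta$ a vector $c(\zeta)\in\RR^{DV(n+1)}$. By \eqref{eqn:periodize},
\[
|\xx-c(\zeta)|^2\le2(n+1)V\eps^2+o(V)
\]
uniformly in $y$ as $L\to\infty$.

For any random vector $\mathbf u$ independent of $Z$ and any constant $c$, the information $I(\mathbf u;\mathbf u+\rho Z)$ is at most the mean relative entropy of the Gaussian law $N(\mathbf u,\rho^2\Id)$ with respect to $N(c,\rho^2\Id)$. This equals $\EE|\mathbf u-c|^2/(2\rho^2)$. We apply this conditionally on $\zeta$ and use $I(\xx;Y)\le H(\zeta)+I(\xx;Y\mid\zeta)$ to obtain
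\[
\limsup_{L\to\infty}\frac{\III(\rho)}V\le G_{n+1}(m)+(n+1)\frac{\eps^2}{\rho^2}.
\]

The law of $F_L^tx$ approximates $F^t_*m$. Thus Propositions \ref{prop:spectrum} and \ref{prop:finite} yield
\begin{multline*}
G_{n+1}(m)+(n+1)\frac{\eps^2}{\rho^2}\ge\Big(1+\frac1\beta\Big)\phi_n(m)-\frac1\beta\sum_{t<n}\big(\phi_1(F^t_*m)+k\big)\\
-s(m)-3k-Cn\rho^\gamma.
\end{multline*}
Divide by $n=n_j$ and let $j\to\infty$. Using \eqref{eqn:Gn} and the fact that $\phi_1$ is continuous and affine, we get
\[
h(\mu)+\frac{\eps^2}{\rho^2}\ge\Big(1+\frac1\beta\Big)\lambda^u-\frac1\beta\big(\phi_1(\mu)+k\big)-C\rho^\gamma.
\]
Letting $\eps\to0$, then $\rho\to0$, and finally $\beta\to\alpha$ proves \eqref{eqn:one-step}.

\subsection{Passing to iterates}

The error $k/\alpha$ in \eqref{eqn:one-step} does not depend on the weights in \ref{H}, so it can be removed by taking powers. Fix $b\in\NN$ and put $n_j'=\lfloor n_j/b\rfloor$. Along a subsequence we have
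\[
\frac1{n_j'}\sum_{l<n_j'}F^{bl}_*m\to\nu,\qquad\frac{\phi_{bn_j'}(m)}{n_j'}\to\lambda'.
\]
Then $\mu=\frac1b\sum_{t<b}F^t_*\nu$. Also $\lambda'\ge b\lambda^u$, since $\phi_{n_j}(m)\le\phi_{bn_j'}(m)+bk\log W$.

For the action generated by $F^b$ and the shifts, the measures $F^t_*\nu$ define systems that are factors of one another. They therefore have the same entropy, which by affinity equals $bh(\mu)$. Applying \eqref{eqn:one-step} to $F^b$ and then using Lemma \ref{lem:average}, we find for $l\le b$ that
\begin{align*}
h(\mu)&\ge\Big(1+\frac1\alpha\Big)\lambda^u-\frac{\phi_b(\nu)+k}{\alpha b}\\
&\ge\Big(1+\frac1\alpha\Big)\lambda^u-\frac1\alpha\Big(\frac{\phi_l(\mu)}l+\frac{2kl\log W+k}b\Big).
\end{align*}
Letting $b\to\infty$ and then $l\to\infty$ gives $h(\mu)\ge\lambda^u-\Delta$. If $\Delta=0$, this reads $h(\mu)\ge\lambda^+(\mu)$, and \S\ref{sec:ruelle} gives equality. This proves Theorem \ref{thm:B}.

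If $\mu\in\MMM$ has finite specific entropy, we may take $m=\mu$. Then $\lambda^u=\lambda^+(\mu)$ and $\Delta=0$, which completes the proof of Theorem \ref{thm:A}.

\section{Proof of intermediate technical results}\label{sec:technical}

\subsection{Proof of Lemma \ref{lem:basic}}

Let $F$ and $F'$ satisfy \ref{H} with weights $w$ and $w'$. Put $v=y-x$ and $u=F'y-F'x$. Since $M$ is bounded, $|u_j|\le C\sum_lw'_l|v_{j+l}|$. Jensen's inequality then gives $|u_j|^{1+\alpha}\le C'\sum_lw'_l|v_{j+l}|^{1+\alpha}$. Substituting the expansion of $F'$ into that of $f$ shows that $F\circ F'$ satisfies \ref{H}, with derivatives given by the chain rule and with weights a constant multiple of the convolution $w*w'$.

By \ref{H}, the map $F_L$ is $C^1$ with $(DF_L(x)v)_i=\sum_j\partial_jf(\sigma^ix)v_{i+j}$, where $v$ is extended periodically. The bound on $\|DF_L\|$ and \eqref{eqn:taylor} follow from Young's convolution inequality on $(\ZZ/L\ZZ)^d$.

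Finally, fix a finite set of sites. The configurations $\sigma^i\pi_Lx$ and $\sigma^ix$ agree on this set for all but $O(L^{d-1})$ of the sites $i\in\Lambda_L$. As $x\mapsto(F^tx)_0$ is bounded and uniformly continuous, \eqref{eqn:periodize} follows. The same observation shows that $(\pi_L)_*m$ approximates $m$.

\subsection{Proof of Proposition \ref{prop:spectrum}}

Consider families of operators of the form
\[
(K(x)v)_i=\sum_j\kappa_j(\sigma^ix)v_{i+j},
\]
where the $\kappa_j$ are continuous $D\times D$ matrix functions on $X$ with $\sum_j\sup\|\kappa_j\|<\infty$. This class is closed under sums, products, transposes, and the substitution $x\mapsto Fx$. For $x\in X_L$ let $K_L(x)$ be the action on $L$-periodic vectors; the passage from $K$ to $K_L$ respects these operations. We have
\[
\tr K_L(x)=\sum_{i\in\Lambda_L}\sum_{j\in L\ZZ^d}\tr\kappa_j(\sigma^ix),
\]
and the terms with $j\ne0$ contribute $o(L^d)$ uniformly in $x$. Hence
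\[
L^{-d}\int\tr K_L\,dm_L\to\int\tr\kappa_0\,dm.
\]

Apply this to $K=g((DF^n)^*DF^n)$ with $g$ a polynomial. The normal directions contribute only the constant $(D-k)g(0)$. So $L^{-d}\int\sum_jg(s_j(DF^n_L)^2)\,dm_L$ converges to a continuous affine function of $m$. By uniform approximation, the same holds for every continuous $g$ on $[0,W^{2n}]$. This gives the existence of $\LLL_n^m$, and shows that $\phi_n$ is continuous and affine.

For $a\in\RR$ put
\[
\phi_n^a(m)=n\int\max(\lambda-a,0)\,d\LLL_n^m=\lim_{L\to\infty}L^{-d}\int\phi(e^{-na}DF_L^n)\,dm_L.
\]
We have $\phi(AB)\le\phi(A)+\phi(B)$, and $(F_L^n)_*m_L$ approximates $F^n_*m$. Therefore $\phi^a_{n+n'}(m)\le\phi^a_n(m)+\phi^a_{n'}(F^n_*m)$. For $\mu\in\MMM$ it follows that $\phi_n^a(\mu)/n$ converges to its infimum. The constants and the functions $\max(\lambda-a,0)$ span a dense subspace of $C([-\infty,\log W])$, so $\LLL_n^\mu$ converges.

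\subsection{Proof of Lemma \ref{lem:average}}

For each $0\le i<l$, cut $[0,n)$ into an initial interval of length $i$, intervals of length $l$, and a final interval of length less than $l$. This gives
\[
a_n(\nu)\le2cl+\sum_{t<n,\ t\equiv i\ (\mathrm{mod}\ l)}a_l(F^t_*\nu).
\]
Now average over $i$ and use concavity.

\subsection{Proof of Lemma \ref{lem:det}}

Let $T$ be the restriction of $J$ to $\{v_0=0\}$. It is block triangular with identity blocks on the diagonal, so $\det T=1$. Let $Gv_0=(DF_L^t(x)v_0)_{1\le t\le n}$. The kernel of $J$ is the graph of $G$, so $J=T\circ(-G,\Id)$. Thus
\[
\det\Gamma=\det(\Id+GG^*)=\det(\Id+G^*G)=(\Jac\Phi)^2.
\]
Since $G^*G\ge(DF_L^n)^*DF_L^n$, we obtain \eqref{eqn:det1}.

The determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks (Fischer's inequality). The diagonal blocks of $\Gamma+\tau^2$ are $(1+\tau^2)\Id+A_tA_t^*$, each of size $kV$. Since $\frac12\log(2+s^2)\le\log^+s+1$, we obtain \eqref{eqn:det2}.

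\subsection{Proof of Lemma \ref{lem:key}}\label{sec:key}

Let $\Pi$ be the orthogonal projection of $\RR^{DV(n+1)}$ onto $\bigoplus_{t\le n}T_{F_L^tx}X_L$, and put $\tilde Jv=(J\Pi v,\ v-\Pi v)$. For $a,a'\in M$, the component of $a'-a$ normal to $M$ at $a$ is $O(|a'-a|^2)$. Together with \eqref{eqn:taylor}, this shows that any other orbit $\xx'=\Phi(x')$ satisfies
\begin{equation}\label{eqn:two-orbits}
|\tilde J(\xx'-\xx)|^2\le C\sum_{t\le n}\sum_{i\in\Lambda_L}|\xx'_{t,i}-\xx_{t,i}|^{2+2\alpha}.
\end{equation}

Put $U=Z-\EE(Z\mid Y)=\rho^{-1}(\EE(\xx\mid Y)-\xx)$. Since $U$ is orthogonal to functions of $Y$,
\begin{equation}\label{eqn:U}
e(\rho)=\EE|U|^2=\EE\langle Z,U\rangle.
\end{equation}

We first show that $\tilde JU$ is small, using the resampling device known in Bayesian inference as the Nishimori identity. Given $Y$, draw $\xx'$ from the conditional law of $\xx$, independently of $\xx$. Then $(\xx',Y)$ has the same law as $(\xx,Y)$. In particular $\xx'$ is an orbit, and $Z'=(Y-\xx')/\rho$ is a standard Gaussian vector. Moreover,
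\[
\xx'-\xx=\rho(Z-Z'),\qquad U=\EE(Z-Z'\mid\xx,Y).
\]
The operator $\tilde J$ depends only on $\xx$. Hence Jensen's inequality and \eqref{eqn:two-orbits} give
\begin{equation}\label{eqn:JU}
\EE|\tilde JU|^2\le C\rho^{2\alpha}\sum_{t,i}\EE|Z_{t,i}-Z'_{t,i}|^{2+2\alpha}\le C'nV\rho^{2\alpha}.
\end{equation}
The last step uses only the marginal laws of $Z_{t,i}$ and $Z'_{t,i}$ in $\RR^D$. This is why the constant is independent of $L$ and $n$.

Now let $S=\Id+\tau^{-2}\tilde J^*\tilde J$. Since $S$ is positive definite,
\[
2\langle Z,U\rangle\le\langle Z,S^{-1}Z\rangle+\langle U,SU\rangle.
\]
Take expectations. As $Z$ is independent of $S$, \eqref{eqn:U} gives
\[
2e(\rho)\le\EE\tr S^{-1}+e(\rho)+\tau^{-2}\EE|\tilde JU|^2.
\]
Splitting the space into $\ker J$, its orthogonal complement among tangent vectors, and the normal vectors, we find
\[
\tr S^{-1}=kV+\tr\frac{\tau^2}{\tau^2+\Gamma}+(D-k)V(n+1)\frac{\tau^2}{1+\tau^2}.
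\]
Together with \eqref{eqn:JU}, this proves the lemma.

\subsection{Proof of Lemma \ref{lem:fine}}

The set $\Sigma=\Phi(X_L)$ is a compact embedded $C^1$ manifold of dimension $kV$. The law of $\xx$ has density $\tilde p=(p/\Jac\Phi)\circ\Phi^{-1}$ on $\Sigma$. Near any of its points, $\Sigma$ is a graph over its tangent space with uniformly small slope. Hence, uniformly in $c\in\Sigma$ as $\rho\to0$,
\[
\Theta_\rho(c):=\int_\Sigma e^{-|z-c|^2/\rho^2}\,d\vol(z)\le(1+o(1))(\pi\rho^2)^{kV/2}.
\]

Let $\xx'$ be as in \S\ref{sec:key}, and put
\[
\psi(z,c)=\frac{e^{-|z-c|^2/\rho^2}}{\Theta_\rho(c)\,\tilde p(z)}.
\]
The integral of $\psi$ against the product of the laws of $\xx$ and $\xx'$ is at most $1$. The data processing inequality and Gibbs' inequality therefore give
\[
\III(\rho)\ge I(\xx;\xx')\ge\EE\log\psi(\xx,\xx').
\]
Since $\EE|\xx-\xx'|^2=2\rho^2e(\rho)$, we obtain
\[
\III(\rho)\ge-2e(\rho)-\frac{kV}2\log(\pi\rho^2)-\int p\log p+\EE\log\Jac\Phi-o(1).
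\]
Lemma \ref{lem:key} with $\tau=\rho^{\alpha/2}$, together with dominated convergence, gives $\limsup_{\rho\to0}e(\rho)\le kV$. The lemma follows because $2+\frac12\log\pi<3$.

\section{Proof of Theorem \ref{thm:C}}\label{sec:usc}

We again bound the entropy at each scale by a count of small singular values. Using Taylor polynomials in place of linear approximations lowers the threshold at scale $\rho$ from $\rho^\alpha$ to an arbitrarily high power of $\rho$. The cost of the defect then becomes arbitrarily small.

\subsection{A covering lemma}

The following is an estimate of Vitushkin--Yomdin type; see \cite{YC04}. We give a proof because we need the dependence of the constant on the dimension.

\begin{lemma}\label{lem:cover}
Let $P\colon\RR^N\to\RR^{N'}$ be a polynomial map of degree at most $r$, where $N'\le N$ and $N\ge2$. Let $\delta>0$, $0<\eta\le1$, and $K\ge0$. Consider the set of $u\in(-1,1)^N$ such that $|P(u)|_\infty<\delta$ and $DP(u)^*DP(u)$ has at most $K$ eigenvalues in $[0,(2\delta/\eta)^2]$. This set can be covered by $N^{CN}\eta^{-K}$ cubes of side $\eta$, where $C=C(r)$.
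\end{lemma}

\begin{proof}
For $\theta\in[\delta/\eta,2\delta/\eta]$, consider the polynomial
\[
g=\det(DP^*DP-\theta^2)\prod_l(1-u_l^2)\prod_l(\delta^2-P_l^2),
\]
of degree at most $4rN$. Let $\Omega$ be the set of $u\in(-1,1)^N$ where $g\ne0$, $|P|_\infty<\delta$, and $DP^*DP$ has at most $K$ eigenvalues below $\theta^2$. This is a bounded union of connected components of $\{g\ne0\}$. The sets $\Omega$ for any $N+1$ distinct values of $\theta$ cover the set in the lemma, so it suffices to cover one of them.

For $E\subset\{1,\dots,N\}$, let $\pi_E$ be the coordinate projection and $i=\#E$. By Sard's theorem we can choose a regular value $c$ of the map $(\partial_lg/g)_{l\notin E}$ on $\Omega$. Its preimage $\Sigma_E$ is an $i$-dimensional manifold; for $i=N$ it is $\Omega$ itself. Every component of every slice $\Omega\cap\pi_E^{-1}(z)$ meets $\Sigma_E$. Indeed, $|g|\exp(-\sum_{l\notin E}c_lu_l)$ vanishes on the relative boundary of the component, so it has an interior maximum.

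We bound the volume of $\Sigma_E$. The map $\Psi(u)=(u,P(u)/\delta)$ takes $\Sigma_E$ into $(-1,1)^{N+N'}$. Its derivative contracts no vector, and expands by at least $1/\eta$ on a subspace of codimension at most $K$. So its Jacobian along $\Sigma_E$ is at least $\eta^{K-i}$. The Cauchy--Binet and area formulas give
\[
\eta^{K-i}\vol_i(\Sigma_E)\le\sum_{\#E'=i}\int_{(-1,1)^i}\#\{u\in\Sigma_E\mid\pi_{E'}\Psi(u)=y\}\,dy.
\]
For almost every $y$, the points counted are non-degenerate solutions of the $N$ polynomial equations $\pi_{E'}\Psi=y$ and $\partial_lg=c_lg$ ($l\notin E$). By B\'ezout's theorem there are at most $(4rN)^N$ of them. There are at most $4^N$ sets $E'$, so
\begin{equation}\label{eqn:volume}
\vol_i(\Sigma_E)\le(32rN)^N\eta^{i-K}.
\end{equation}
Here $\vol_0$ denotes cardinality.

Consider the grid $a+\eta\ZZ^N$. Given a closed grid cube that meets $\Omega$, take a closed face of least dimension that meets $\Omega$. It spans an affine space $\pi_E^{-1}(z)$ with $z\in\pi_E(a+\eta\ZZ^N)$. Its relative boundary misses $\Omega$, so it contains a whole component of the slice. Hence it contains a point $u\in\Sigma_E$ with $\pi_Eu\in\pi_E(a+\eta\ZZ^N)$.

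Averaged over $a\in[0,\eta)^N$, the number of such points of $\Sigma_E$ is at most $\eta^{-i}\vol_i(\Sigma_E)$. Each point lies in at most $2^N$ cubes, and there are $2^N$ sets $E$. By \eqref{eqn:volume}, for some $a$ at most $(128rN)^N\eta^{-K}$ cubes meet $\Omega$.
\end{proof}

\subsection{Counting small singular values}

Suppose that $f$ depends on the sites with $|j|_\infty\le R$. Extend it to a compactly supported $C^\infty$ map $(\RR^D)^{[-R,R]^d}\to\RR^D$. For the rest of this section, derivatives refer to this extension, and $W_0=1+\sum_j\sup\|\partial_jf\|$.

Let $B_n=[0,n)\times\Lambda_n$. For $x\in X$ define an operator on $(\RR^D)^{B_n}$ by $(J_nv)_{0,i}=v_{0,i}$ and
\[
(J_nv)_{t,i}=v_{t,i}-\sum_{j:\,i+j\in\Lambda_n}\partial_jf(\sigma^iF^{t-1}x)\,v_{t-1,i+j}\qquad(t\ge1).
\]
Let $\kappa_n(x,\tau)$ be the number of its singular values that are at most $\tau$. This is the largest dimension of a subspace on which $|J_nv|\le\tau|v|$. For $\mu\in\MMM$ put $\NNN_n(\tau)=n^{-d-1}\int\kappa_n(x,\tau)\,d\mu$.

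Since $\det J_n=1$ and $\|J_n\|\le W_0$, we have $\sum_j\log^+(1/s_j(J_n))\le Dn^{d+1}\log W_0$. Hence
\begin{equation}\label{eqn:budget}
\int_0^1\NNN_n(\tau)\,\frac{d\tau}\tau\le D\log W_0.
\end{equation}
If $n$ divides $n'$, tile $B_{n'}$ by translates of $B_n$. The operator $J_{n'}$ differs from the direct sum of the operators of the tiles in a proportion $O(1/n)$ of its rows. A perturbation changes the count of singular values by at most its rank, so invariance of $\mu$ gives
\begin{equation}\label{eqn:tiling}
\NNN_n(\tau)\le\NNN_{n'}(\tau)+C/n.
\end{equation}

\subsection{From one scale to the next}

Fix an integer $r\ge8$. From now on constants may depend on $f$ and $r$, but not on $\mu$ or $j$. Put
\[
\rho_j=\exp(-4^j),\qquad\tau_j=\rho_j^{\,r-7},\qquad n_j=16^j.
\]

\begin{proposition}\label{prop:step}
There are $C$ and $j_*$ with the following property. Given $j\ge j_*$, $\mu\in\MMM$, and a finite partition $\QQQ$ of $M$ with $\diam\QQQ<\rho_j$, there is a finite partition $\QQQ'$ with $\diam\QQQ'<\rho_{j+1}$ such that
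\[
h(\mu,\QQQ')\le h(\mu,\QQQ)+4^{j+1}\NNN_{n_j}(\tau_j)+Cj2^{-j}.
\]
\end{proposition}

\begin{proof}
We drop the index $j$ and write $B=B_n$, $\Lambda=\Lambda_n$, and $n=qb$ with $b=2^j$ and $q=8^j$. Let $\Lambda^-$ be the set of $i$ with $i+[-Rb,Rb]^d\subset\Lambda$, so that $\#(\Lambda\setminus\Lambda^-)\le Cn^d/q$. By the chain rule, for $t\le b$ the derivatives of $x\mapsto(F^tx)_i$ of orders $1$ to $r$ are bounded by $e^{Cb}$ with respect to the supremum norm.

\emph{Step 1: polynomial equations.} Let $Y$ be a non-empty intersection of an atom of $\QQQ^B$ with a level set $\{\kappa_n(\cdot,\tau)=\kappa\}$, and fix $y\in Y$. Sample the orbit of $x\in Y$ every $b$ steps:
\[
u(x)=\rho^{-1}\big((F^{ab}x)_i-(F^{ab}y)_i\big)_{0\le a<q,\ i\in\Lambda}\in(-1,1)^N,\qquad N=Dqn^d.
\]
For $a\le q-2$ and $i\in\Lambda^-$ we have $u_{a+1,i}=g_{a,i}(u_a)$, where
\[
g_{a,i}(v)=\rho^{-1}\big(F^b(F^{ab}y+\rho v)-F^{(a+1)b}y\big)_i.
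\]
The $r$th derivative of $g_{a,i}$ is at most $e^{Cb}\rho^{r-1}$. Let $P_{a,i}(u)$ be $u_{a+1,i}$ minus the Taylor polynomial of degree $r-1$ of $g_{a,i}$ at $0$, evaluated at $u_a$. Put $\delta=\rho^{r-2}$ and $\eta=\rho^4$. Both $b$ and $\log N$ are $o(4^j)$. So for large $j$ and all $x\in Y$ we have
\[
|P(u(x))|_\infty<\delta,\qquad\|DP(u(x))-J'\|<\delta,
\]
where $(J'w)_{a,i}=w_{a+1,i}-(DF^b(F^{ab}x)w_a)_i$ and the second norm is the Euclidean operator norm.

\emph{Step 2: the number of uncontrolled directions.} Suppose that $|DP(u(x))w|\le(2\delta/\eta)|w|$ on a subspace of $\RR^N$ of dimension $K$. On this subspace $|J'w|\le3\rho^{r-6}|w|\le\tau|w|$.

Extend $w$ to $v\in(\RR^D)^B$ by requiring that $v_{ab}=w_a$ and that $J_nv$ vanish at all times not divisible by $b$. Then $|v|\ge|w|$. The entries of $J_nv$ at the points $(ab,i)$ with $a\ge1$ and $i\in\Lambda^-$ are the entries of $J'w$. At most $Cn^d$ other entries can be non-zero. After imposing that they vanish, we have $|J_nv|\le\tau|v|$. Hence $K\le\kappa+Cn^d$.

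By Lemma \ref{lem:cover}, we can split $Y$ into at most $N^{CN}\rho^{-4(\kappa+Cn^d)}$ Borel pieces, on each of which $u$ stays in a cube of side $\eta$. Doing this for every $Y$ gives a finite partition $\RRR$ of $X$. There are at most $D\#B+1$ values of $\kappa$, and $N=D2^{-j}\#B$. Therefore
\begin{equation}\label{eqn:RQ}
\frac{H_\mu(\RRR\mid\QQQ^B)}{\#B}\le4^{j+1}\NNN_n(\tau)+Cj2^{-j}.
\end{equation}

\emph{Step 3: the new partition.} Put $B^-=[0,n)\times\Lambda^-$. On an atom of $\RRR$, each coordinate of $(F^tx)_i$ with $(t,i)\in B^-$ stays in an interval of length $e^{Cb}\rho^5$. Let $\QQQ'$ be the partition of $M$ by a uniformly random translate of the grid of side $\rho^4/(2\sqrt D)$ in $\RR^D$.

For large $j$, each of these intervals is cut by the grid at most once. For a given atom, the expected number of intervals that are cut is at most $C\#B\,e^{Cb}\rho\le1$. So for some translate we have $H_\mu((\QQQ')^{B^-}\mid\RRR)\le\log2$.

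Each atom of $\QQQ$ meets at most $(C\rho^{-3})^D$ atoms of $\QQQ'$. Thus
\[
H_\mu\big((\QQQ')^{B\setminus B^-}\mid\QQQ^B\big)\le C4^j\#B/q=C2^{-j}\#B.
\]
Tiling large boxes by translates of $B$ gives
\[
h(\mu,\QQQ')\le h(\mu,\QQQ)+\frac{H_\mu((\QQQ')^B\mid\QQQ^B)}{\#B},
\]
and the proposition follows from \eqref{eqn:RQ} and the two bounds just obtained.
\end{proof}

\subsection{Summing over scales}

Let $j_0\ge j_*$ and $\diam\QQQ<\rho_{j_0}$. Apply Proposition \ref{prop:step} successively for $j_0\le j\le j_1$. We have $\log(\tau_{j-1}/\tau_j)=\frac34(r-7)4^j$. So \eqref{eqn:tiling} and monotonicity in $\tau$ give
\[
4^{j+1}\NNN_{n_j}(\tau_j)\le\frac{16}{3(r-7)}\int_{\tau_j}^{\tau_{j-1}}\NNN_{n_{j_1}}(\tau)\,\frac{d\tau}\tau+C4^{-j}.
\]
Sum over $j$, use \eqref{eqn:budget}, and let $j_1\to\infty$. This yields
\[
h(\mu)\le h(\mu,\QQQ)+\frac{16D\log W_0}{3(r-7)}+Cj_02^{-j_0}\qquad\text{for all }\mu\in\MMM.
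\]
Given $\eps>0$, choose first $r$ and then $j_0$ so that the last two terms add up to less than $\eps$. Given $\mu_0\in\MMM$, choose $\QQQ$ with $\diam\QQQ<\rho_{j_0}$ and with null boundary for the one-site marginal of $\mu_0$. Then $h(\cdot,\QQQ)$ is upper semi-continuous at $\mu_0$, so
\[
\limsup_{\mu\to\mu_0}h(\mu)\le h(\mu_0,\QQQ)+\eps\le h(\mu_0)+\eps.
\]
Since $\MMM$ is compact and non-empty, Theorem \ref{thm:C} follows.

\section{Proof of Theorems \ref{thm:finite}--\ref{thm:example}}\label{sec:app-pf}

\subsection{Proof of Theorem \ref{thm:finite}}

The first inequality is Ruelle's \cite{Ru78}. The measure $\mu$ lies in $\MMM$, since it is a limit of measures in $\MMM$. By subadditivity, $\Sigma^+(\nu_L)\le\frac1n\int\phi(DF_L^n)\,d\nu_L$ for every $n$. Proposition \ref{prop:spectrum} then gives $\limsup_LL^{-d}\Sigma^+(\nu_L)\le\phi_n(\mu)/n$. Let $n\to\infty$ and apply Theorem \ref{thm:A}.

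\subsection{Proof of Theorem \ref{thm:flow}}

Extend $\xi$ to a smooth compactly supported function of the coordinates $x_j\in\RR^D$ with $|j|_\infty\le R$. The equations then define a flow on $\ell^\infty(\ZZ^d,\RR^D)$ that preserves $X$. Let $(Qa)_i=C\sum_{|j|_\infty\le R}a_{i+j}$ with $C$ large. The operator $e^Q$ is convolution with a non-negative summable kernel. In this proof, absolute values, squares, and inequalities are taken site by site.

Let $v(t)$ be the difference of two solutions. Let $z(t)$ solve the equation linearized along the first of them, with $z(0)=v(0)$. Gronwall's inequality gives $|v(t)|,|z(t)|\le e^Q|v(0)|$ for $0\le t\le1$. By Cauchy--Schwarz, $|v(t)|^2\le Ce^Q(|v(0)|^2)$. Taylor's formula gives
\[
|v-z|(t)\le\int_0^tQ\big(|v-z|+|v|^2\big)\,ds,
\]
and hence $|v-z|(1)\le CQe^{2Q}(|v(0)|^2)$.

These bounds give continuity of the flow in the product topology and summable bounds for the partial derivatives. The derivatives are continuous because the Picard series of the linearized equation converges uniformly. For two solutions in $X$, replacing $v_j(0)$ by its tangential part changes it by $O(|v_j(0)|^2)$. Thus \ref{H} holds with $\alpha=1$.

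The Heisenberg flow on $X_L$ preserves volume and $\mathcal H_L$, so every periodic Gibbs state lies in $\MMM$. For $L>l$, the conditional density of the spins in $\Lambda_l$ given the other spins is at most $e^{Cl^d}$, uniformly in $L$. The same bound holds for the marginal density and passes to the limit. So periodic Gibbs states have finite specific entropy, and Theorem \ref{thm:A} applies.

\subsection{Proof of Theorem \ref{thm:example}}

The map is a composition of two shears, so it preserves Lebesgue measure on $X$ and on each $X_L$. Let $L\ge3$ and $V=L^d$. The derivative of $F_L$ is
\[
\delta p'=\delta p+S\,\delta q,\qquad\delta q'=\delta q+\delta p',
\]
where $S$ is the Laplacian of the discrete torus with edge weights $g'(q_i-q_j)\in[0,2K]$. Thus $S$ is symmetric, $0\le S\le8dK$, and the mean of $\tr S$ is $2dKV$.

We use the cone argument of Wojtkowski \cite{Wo85}. If $B\ge0$ is symmetric, then on the subspace $\{\delta p=B\,\delta q\}$ we have $\delta q'=(\Id+B+S)\delta q$. The image is the subspace defined by $B'=(B+S)(\Id+B+S)^{-1}$, which is again symmetric and non-negative.

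Starting from $B=0$, we see that the $\delta q$-to-$\delta q$ block of $DF_L^n$ has determinant at least $\prod_{t<n}\det(\Id+S\circ F_L^t)$. This determinant is a minor of $DF_L^n$, so it is at most $e^{\phi(DF_L^n)}$. By concavity of the logarithm,
\[
\log\det(\Id+S)\ge\frac{\log(1+8dK)}{8dK}\tr S.
\]
Integrating gives $\phi_n(\mu)\ge\frac n4\log(1+8dK)$, and Theorem \ref{thm:A} completes the proof.

\end{document}
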